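# List edge-colouring with Δ + O(log Δ) colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple graph of maximum degree Δ has list chromatic index at most Δ + O(log Δ). The best published error term was O(Δ^{1/2} log⁴ Δ), due to Molloy and Reed, and Molloy has announced Δ^{2/5} polylog Δ. Our bound holds for the Alon–Tarsi number of the line graph, and hence also for online list colouring. The proof has two parts. A residue argument shows that Alon–Tarsi certificates for regular factors of a graph can be combined at the price of one colour for each additional factor. A decomposition theorem splits every simple graph into O(log Δ) bipartite graphs whose maximum degrees sum to Δ + O(log Δ).

## 1. Introduction

Graphs and multigraphs are finite and loopless, and logarithms are natural. The *list chromatic index* $\chi'_\ell(G)$ is the least $k$ such that, whenever each edge is given a list of $k$ colours, the edges can be properly coloured from their lists. Vizing conjectured that $\chi'_\ell(G)\le\Delta+1$ for every simple graph of maximum degree $\Delta$. The List Edge-Colouring Conjecture asserts, more strongly, that $\chi'_\ell(G)=\chi'(G)$; see [14, Problem 12.20].

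**Previous results.** The case $G=K_{n,n}$ is the Dinitz problem. Janssen [13] used the method of Alon and Tarsi [2] to prove that $\chi'_\ell(K_{r,n})=n$ for $r<n$, and hence that $\chi'_\ell(K_{n,n})\le n+1$. Galvin [7] then proved $\chi'_\ell=\Delta$ for all bipartite multigraphs by a different method. Exact results are known for several other classes, including complete graphs of odd order [9] and of certain even orders (see [12]). For general simple graphs the bounds are as follows.

| Upper bound on $\chi'_\ell-\Delta$ | Source |
|---|---|
| $o(\Delta)$ | Kahn [15] |
| $O(\Delta^{2/3}\sqrt{\log\Delta})$ | Häggkvist and Janssen [9] |
| $O(\Delta^{1/2}\log^4\Delta)$ | Molloy and Reed [19] |
| $\Delta^{2/5}\operatorname{polylog}\Delta$ | announced by Molloy [18] |

**New results.** Order the edges of a multigraph $G=(V,E)$. For $S\subseteq E$ put
$$P_S(x)=\prod_{v\in V}\ \prod_{\substack{e<f\text{ in }S\\ e,f\ni v}}(x_f-x_e).$$
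Let $\mathrm{AT}'(G)$ be the least $k$ such that some monomial with all exponents less than $k$ has nonzero coefficient in $P_E$. For simple $G$, this is the Alon–Tarsi number of the line graph. Alon and Tarsi [2] proved that $\chi'_\ell(G)\le \mathrm{AT}'(G)$. Schauz [22] proved that $\mathrm{AT}'(G)$ also bounds the online list chromatic index.

**Theorem 1.** *There is an absolute constant $C$ such that every simple graph $G$ of maximum degree $\Delta\ge2$ satisfies*
$$\chi'_\ell(G)\le \mathrm{AT}'(G)\le\Delta+C\log\Delta .$$

Theorem 1 follows at once from the next two theorems.

**Theorem 2.** *If a multigraph $G$ is the edge-disjoint union of $t\ge1$ bipartite multigraphs with maximum degrees $D_1,\dots,D_t$, then*
$$\mathrm{AT}'(G)\le D_1+\dots+D_t+4t-1 .$$

**Theorem 3.** *There is an absolute constant $C'$ such that every simple graph of maximum degree $\Delta\ge2$ is the edge-disjoint union of at most $C'\log\Delta$ bipartite graphs whose maximum degrees sum to at most $\Delta+C'\log\Delta$.*

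Dividing the colours at random among the pieces of a decomposition loses about $\sqrt\Delta$ colours. Theorem 2 avoids this loss because it never divides the colours. Its case $t=1$ gives $\mathrm{AT}'\le\Delta+3$ for every bipartite multigraph. Thus the method Janssen used for rectangles works for all bipartite multigraphs, up to an additive constant.

The number of pieces in Theorem 3 has the optimal order, since $K_{\Delta+1}$ needs at least $\log_2(\Delta+1)$ pieces. Ferber, Frederickson, Mao, Yepremyan and Zhu [5] obtained decompositions into logarithmically many regular bipartite graphs for pseudorandom graphs. Theorem 3 assumes nothing about expansion or the number of vertices.

Section 2 proves Theorem 2, and Sections 3–5 prove Theorem 3. Section 6 gives consequences for total colouring and for multigraphs.

## 2. The algebraic part

If $H$ is a subgraph of $G$, then $P_{E(H)}$ divides $P_{E(G)}$, so $\mathrm{AT}'(H)\le\mathrm{AT}'(G)$.

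If $G$ is $k$-regular, then $P_E$ is homogeneous of degree $(k-1)|E|$. Let $c(G)$ be its *central coefficient*, the coefficient of $\prod_e x_e^{k-1}$. Up to sign, $c(G)$ does not depend on the order of the edges.

**Lemma 4 (gluing).** *Let the multigraph $G=(V,E)$ be the edge-disjoint union of spanning subgraphs $G_j=(V,E_j)$, $1\le j\le t$. Suppose that $G_j$ is $k_j$-regular, with $k_j\ge1$ and $c(G_j)\neq0$. Put $k=\sum_jk_j$. Then $\mathrm{AT}'(G)\le k+t-1$.*

*Proof.* Fix distinct complex numbers $a_1,\dots,a_t$. Put $m_{ej}=k_j$ if $e\in E_j$, and $m_{ej}=k_j-1$ otherwise. For each edge $e$, define a linear functional on $\mathbb C[x]$ by
$$\varphi_e(f)=\sum_{j=1}^t\operatorname*{Res}_{x=a_j}\ \frac{f(x)}{\prod_{i=1}^t(x-a_i)^{m_{ei}}}.$$
The denominator has degree $k-t+1$. The residues of a rational function of degree at most $-2$ sum to zero, so
$$\varphi_e(x^m)=0\qquad\text{for }0\le m<k-t. \tag{1}$$
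Let $\Phi$ be the functional that applies $\varphi_e$ in the variable $x_e$ for every $e$. We claim that $\Phi(P_E)\ne0$.

Expanding the sums over $j$ writes $\Phi(P_E)$ as a sum over ordered partitions $(S_1,\dots,S_t)$ of $E$, with empty parts allowed. In the term for such a partition, the residue in $x_e$ is taken at $a_j$ when $e\in S_j$.

Substitute $x_e=a_j+z_e$ for $e\in S_j$. A factor $x_f-x_e$ becomes $z_f-z_e$ if $e$ and $f$ lie in the same part, and has a nonzero constant term otherwise. The term therefore equals the coefficient of
$$\prod_j\prod_{e\in S_j}z_e^{m_{ej}-1}\qquad\text{in}\qquad U(z)\prod_jP_{S_j}(z), \tag{2}$$
where $U$ is a power series, depending on the partition, with $U(0)\ne0$.

Suppose this coefficient is nonzero. Comparing degrees in the variables of $S_j$ gives
$$\deg P_{S_j}\le (k_j-1)|S_j|-|S_j\setminus E_j| .$$
Let $d_j(v)$ be the degree of $v$ in $S_j$. Since $d^2\ge2k_jd-k_j^2$ and $|E_j|=k_j|V|/2$, we also have
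$$\deg P_{S_j}=\tfrac12\sum_vd_j(v)^2-|S_j|\ \ge\ (2k_j-1)|S_j|-k_j|E_j| .$$
Together these give
$$|S_j|-|E_j|\le-\frac{|S_j\setminus E_j|}{k_j}.$$
The left sides sum to zero over $j$. Hence $S_j\subseteq E_j$ for every $j$, and so $S_j=E_j$ for every $j$.

For this partition, the monomial in (2) has the same degree as $\prod_jP_{E_j}$. Its coefficient is therefore $U(0)\prod_jc(G_j)\ne0$. This proves the claim.

By (1), $P_E$ contains a monomial in which every exponent is at least $k-t$. Each variable occurs in exactly $2k-2$ linear factors of $P_E$, so
$$P_E\big((1/x_e)_e\big)\prod_ex_e^{2k-2}=\pm P_E(x).$$
Thus $P_E$ also contains a monomial in which every exponent is at most $2k-2-(k-t)=k+t-2$. ∎

The next lemma is a form of Glynn's determinant congruence [8]. We include a proof.

**Lemma 5.** *If $p$ is prime and $G$ is a $(p-1)$-regular bipartite multigraph, then $c(G)\equiv\pm1\pmod p$.*

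*Proof.* Put $k=p-1$ and $\Gamma=\{0,\dots,k-1\}$. Let $A$ and $B$ be the sides of $G$, each identified with $\{1,\dots,n\}$. Let $E(v)$ be the set of edges at $v$.

Expand the Vandermonde product at each vertex $v$ as a signed sum over bijections $\pi_v:E(v)\to\Gamma$. A choice of bijections contributes to $c(G)$ exactly when $\pi_a(e)+\pi_b(e)=k-1$ for every edge $e=ab$ with $a\in A$. Setting $\kappa(e)=\pi_a(e)$ identifies these choices with the proper edge-colourings $\kappa:E\to\Gamma$. Hence
$$c(G)=\pm\sum_\kappa\prod_{v}\operatorname{sgn}(\kappa|_{E(v)}).$$

Consider the bijections $\alpha:E\to A\times\Gamma$ and $\beta:E\to B\times \Gamma$ that record the relevant end of an edge and its colour. Order their targets lexicographically. Up to a sign independent of $\kappa$, the summand above equals $\operatorname{sgn}(\alpha)\operatorname{sgn}(\beta)=\operatorname{sgn}(\beta\alpha^{-1})$. This is the product of the signs of the $k$ colour classes, viewed as bijections $A\to B$. So $\pm c(G)$ is the coefficient of $\prod_ex_e$ in $(\det X)^{p-1}$, where $X_{ab}$ is the sum of $x_e$ over the edges joining $a$ to $b$.

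Now work over the infinite field $F=\mathbb F_p(x_e:e\in E)$. For $Y\in GL_n(F)$, the substitution $z_a\mapsto\sum_bY_{ab}z_b$ preserves the ideal $(z_1^p,\dots,z_n^p)$ of $F[z_1,\dots,z_n]$. It acts on the one-dimensional top-degree part of the quotient by the scalar
$$h(Y)=[z_1^{p-1}\cdots z_n^{p-1}]\ \prod_a\Big(\sum_bY_{ab}z_b\Big)^{p-1}.$$
The function $h$ is multiplicative, so it equals $1$ on the commutator subgroup $SL_n(F)$. It equals $\det^{p-1}$ on diagonal matrices, and hence on all of $GL_n(F)$.

The matrix $X$ is invertible because $G$ has a perfect matching. The coefficient of $\prod_ex_e$ in $h(X)$ is $((p-1)!)^n$, which is $(-1)^n$ in $\mathbb F_p$. ∎

*Proof of Theorem 2.* Every odd integer greater than $5$ is a sum of three primes [11]. It follows that every positive integer $D$ is a sum of at most four numbers of the form $p-1$ with $p$ prime. For even $D\ge4$, apply the theorem to $D+3$. For odd $D\ge5$, add the summand $2-1$ to a representation of $D-1$. For $D\le3$, use $D$ copies of $2-1$.

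By König's theorem, the $i$th bipartite multigraph is a union of $D_i$ disjoint matchings. Grouping these matchings, we decompose $G$ into at most $4t$ spanning bipartite multigraphs $G_j$ such that $\Delta(G_j)\le k_j$, each $k_j+1$ is prime, and $\sum_jk_j=\sum_iD_i$.

Take two copies of $G$. For each $v$ and $j$, join the two copies of $v$ by $k_j-d_{G_j}(v)$ new edges, and assign these to the $j$th piece. That piece is now spanning and $k_j$-regular. It is bipartite, as one sees by exchanging the sides in the second copy. Apply Lemmas 5 and 4, and pass to the subgraph $G$. ∎

Vinogradov's three-primes theorem, used in place of [11], gives Theorem 2 with some absolute constant in place of $4$. That is enough for Theorem 1.

## 3. A thin pairing

For a function $w$ on the edges of a graph, write $d_w(v)=\sum_{e\ni v}w_e$. For a vertex set $Z$, let $\partial Z$ be the set of edges with exactly one end in $Z$.

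A uniformly random bipartition is too unbalanced for Theorem 3: in $K_{\Delta+1}$, its sides typically differ in size by about $\sqrt\Delta$. We shall instead pair the vertices and put partners on opposite sides. This section constructs a pairing in which few pairs cross any light cut.

We use the following case of a theorem of Marcus, Spielman and Srivastava [16, Corollary 1.5].

> Let $\mathcal Q=\sum_i\ell_i^2$ be a positive definite quadratic form, where the $\ell_i$ are finitely many real linear forms with $\ell_i^2\le\delta\mathcal Q$. Then the indices can be split into two sets so that each partial sum is at most $(2^{-1/2}+\sqrt\delta)^2\mathcal Q$.

The iteration in the next lemma is standard; compare [20]. The use of [16] to find thin trees is due to Harvey and Olver [10].

**Lemma 6.** *There is an absolute constant $K_0$ such that, under the hypotheses above, some partial sum $\sum_{i\in I}\ell_i^2$ is positive definite and at most $K_0\delta\mathcal Q$.*

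*Proof.* Start with $\mathcal Q_0=\mathcal Q$ and $\delta_0=\delta$. Suppose that every term of the partial sum $\mathcal Q_j$ is at most $\delta_j\mathcal Q_j$, and that $\delta_j\le1/400$. Put $\eta_j=5\sqrt{\delta_j}\le1/4$. The quoted theorem splits $\mathcal Q_j$ into two parts, each at most $\frac12(1+\eta_j)\mathcal Q_j$. Either part $\mathcal Q_{j+1}$ therefore satisfies
$$\tfrac12(1-\eta_j)\mathcal Q_j\le\mathcal Q_{j+1}\le\tfrac12(1+\eta_j)\mathcal Q_j .$$
We may take $\delta_{j+1}=2\delta_j/(1-\eta_j)$.

Stop at the first $J$ with $\delta_J>1/400$. The $\eta_j$ increase by factors of at least $\sqrt2$, so $\sum_{j<J}\eta_j<1$. Hence
$$\delta_J\mathcal Q_J\le\delta\mathcal Q\prod_{j<J}\frac{1+\eta_j}{1-\eta_j}\le e^3\delta\mathcal Q .$$
Take $K_0=400e^3$. ∎

**Lemma 7.** *There is an absolute constant $K\ge1$ with the following property. Let $H$ be a simple graph with weights $w:E(H)\to[0,1]$ such that $d_w(x)=W>0$ for all $x$. Every set $T\subseteq V(H)$ has a partition into blocks of size one or two such that, for every $Z\subseteq V(H)$, at most*
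$$K\,\frac{w(\partial Z)+|Z|}{W}$$
*blocks meet $Z$ in exactly one vertex.*

*Proof.* Add a root, joined to every vertex by an edge of weight $1$. For real functions $f$ vanishing at the root, let
$$\mathcal E(f)=\sum_{xx'\in E(H)}w_{xx'}(f(x)-f(x'))^2+\sum_{x\in V(H)}f(x)^2 .$$
Since $H$ is simple and $w\le1$, every $x\in V(H)$ satisfies
$$Wf(x)^2\le2\sum_{x'\in N_H(x)}w_{xx'}\big((f(x)-f(x'))^2+f(x')^2\big)\le2\mathcal E(f).$$
Thus $(f(x)-f(x'))^2\le8\mathcal E(f)/W$ for any two vertices, including the root.

Choose $L$ so large that $\lceil Lw_e\rceil\le2Lw_e$ for every edge $e$ of the enlarged graph. For each such edge $e=xx'$, take $\lceil Lw_e\rceil$ copies of the linear form $f(x)-f(x')$. The sum $\mathcal Q$ of their squares satisfies $L\mathcal E\le\mathcal Q\le2L\mathcal E$.

Lemma 6, with $\delta=8/(LW)$, gives a positive definite partial sum that is at most $16K_0\mathcal E/W$. Its edges form a connected spanning subgraph of the enlarged graph, since otherwise the indicator of a component avoiding the root would be a null vector. Take a spanning tree of this subgraph. Putting $f=\mathbf 1_Z$ shows that at most $16K_0(w(\partial Z)+|Z|)/W$ tree edges leave $Z$.

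Add the root to $T$ if $|T|$ is odd. Pair the resulting vertices so that the total length of the tree paths between partners is least. These paths are edge-disjoint, because two paths sharing an edge could be re-paired with smaller total length. The partner of the root, if there is one, becomes a singleton block. If a block meets $Z$ in exactly one vertex, then its path contains a tree edge leaving $Z$. Take $K=16K_0$. ∎

## 4. A nearly regular fractional bipartite subgraph

The following proposition is the main step towards Theorem 3. Its bound on squared weights will make the logarithmic part of the error decay geometrically when we iterate.

**Proposition 8.** *There are absolute constants $N_0$ and $C_0$ with the following property. Let $G=(V,E)$ be a simple graph of maximum degree at most $N$, where $N\ge N_0$. Let $(\log N)^2\le Q\le W$, and let $w:E\to[0,1]$ satisfy*
$$d_w(v)=W,\qquad d_{w^2}(v)\le Q\qquad(v\in V).$$
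*Then there is a function $y$ on $E$, with $0\le y\le w$ and with bipartite support, such that every $v$ satisfies*
$$\Big|d_y(v)-\frac W4\Big|\le C_0\Big(1+\frac QW\log N\Big),\qquad d_{(w-y)^2}(v)\le0.69\,Q .$$

We choose a random bipartition and then correct the degrees by a flow. The existence of the flow requires an inequality for every vertex set. The local lemma gives estimates for a family of sets with short descriptions, and an approximation argument transfers them to all sets. This has similarities with the use of the local lemma in [4] and with the greedy approximation in [6].

We use three standard tools.

- **Bounded differences** [17]. If $U$ is a function of independent variables, and changing the $i$th variable changes $U$ by at most $c_i$, then $\Pr(|U-\mathbb EU|>a)\le2\exp(-2a^2/\sum c_i^2)$.
- **The local lemma** [1]. Consider finitely many events determined by independent variables, and write $A\sim A'$ when distinct events share a variable. If there are $\xi_A\in(0,1)$ with $\Pr(A)\le\xi_A\prod_{A'\sim A}(1-\xi_{A'})$ for all $A$, then with positive probability none of the events occurs.
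- **Max-flow min-cut.** In an undirected network, prescribed net outflows with total zero can be realized if, for every vertex set, the absolute value of their sum over the set is at most the capacity of its boundary.

*Proof of Proposition 8.* Put $\gamma=1/1000$ and $C_1=56K/\gamma$.

**Step 1: the random bipartition.** Let $H$ be the bipartite double cover of $G$. Its vertex set is $V\times\{+1,-1\}$. Each edge $uv$ of $G$ gives the two edges $(u,+1)(v,-1)$ and $(u,-1)(v,+1)$, both of weight $w_{uv}$.

For $x=(v,\epsilon)$ write $\epsilon(x)=\epsilon$. Let $w_x\in\mathbb R^{V(H)}$ be the vector of weights from $x$, with zeros at non-neighbours. Its entries sum to $W$, and $\|w_x\|_2^2\le Q$. For $X,Z\subseteq V(H)$ write
$$w(x,X)=\langle w_x,\mathbf 1_X\rangle,\qquad m(Z)=w(\partial Z),\qquad M(Z)=m(Z)+|Z| .$$

Apply Lemma 7 to $H$ with $T=V\times\{+1\}$, and regard the result as a partition of $V$ into blocks. Let $Z^\epsilon=\{v:(v,\epsilon)\in Z\}$. Exchanging the two sides is a weight-preserving automorphism of $H$. So, for every $Z$ and both values of $\epsilon$,
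$$\text{at most }KM(Z)/W\text{ blocks meet }Z^\epsilon\text{ in exactly one vertex.} \tag{3}$$

Choose $\sigma:V\to\{\pm1\}$ independently on the blocks, uniformly subject to partners receiving opposite signs. Put $R=\{(v,\sigma_v):v\in V\}$. Then $H[R]$ is a copy of the bipartite subgraph of $G$ formed by the edges $uv$ with $\sigma_u\ne\sigma_v$.

For $e\in E(H)$, let $I_e$ be the indicator that both ends of $e$ lie in $R$. For $e\in\partial Z$, let $\epsilon_Z(e)$ be the value of $\epsilon$ at the end of $e$ in $Z$. Define
$$U_1(Z)=\sum_{e\in\partial Z}w_e\big(I_e-\tfrac14\big),\qquad U_2(Z)=\sum_{e\in\partial Z}\epsilon_Z(e)\,w_e\big(I_e-\tfrac14\big),\qquad U_3(Z)=W\!\!\sum_{(v,\epsilon)\in Z}\!\!\sigma_v .$$
We claim that, for every fixed $Z$ and every integer $s\ge1$, with probability at least $1-N^{-13s}$,
$$|U_i(Z)|\le\gamma\, m(Z)+|Z|+C_1sW\log N\qquad(i=1,2,3). \tag{4}$$

Assume $Z\neq\emptyset$. We have $\mathbb EI_e=1/4$ unless $e$ comes from an edge between partners, in which case $\mathbb EI_e=1/2$. Each vertex of $H$ lies on at most one such edge, and its weight is at most $1$. Also $\mathbb EU_3=0$. Hence $|\mathbb EU_i|\le|Z|/4$ for each $i$.

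Reversing the signs on a block $B$ changes $U_1$ and $U_2$ by at most the total weight $c_B$ of the edges of $\partial Z$ meeting $B\times\{\pm1\}$. Here $c_B\le4W$ and $\sum_Bc_B\le2m(Z)$, so $\sum_B c_B^2\le8Wm(Z)$. By (3), at most $2KM(Z)/W$ blocks affect $U_3$, each by at most $4W$. In all three cases, the squared differences sum to at most $32KWM(Z)$.

Put $\tau=C_1sW\log N$. Since $(\gamma M(Z)+\tau)^2\ge4\gamma M(Z)\tau$,
$$\Pr\big(|U_i-\mathbb EU_i|>\gamma M(Z)+\tau\big)\le2\exp\Big(-\frac{\gamma\tau}{4KW}\Big)=2N^{-14s}.$$
A union bound over $i$ proves the claim.

We shall also require, for each $v\in V$, that
$$\Big|\sum_uw_{uv}\sigma_u\Big|\le\gamma Q,\qquad\Big|\sum_uw_{uv}^2\sigma_u\Big|\le\gamma Q. \tag{5}$$
For each of these sums, the squared differences total at most $4Q$. So (5) fails at $v$ with probability at most $4e^{-\gamma^2Q/2}$, which is at most $N^{-13}$ when $N_0$ is large.

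**Step 2: the local lemma.** A *code of length $s$* is a sequence $(x_1,a_1),\dots,(x_s,a_s)$ with
$$x_i\in V(H),\qquad a_i\in\{0,1,-1\},\qquad \operatorname{dist}_H(x_i,x_{i+1})\le5 .$$
It determines a vector and a set, neither of which depends on $\sigma$:
$$g=\frac{W}{16Q}\sum_{i=1}^sa_iw_{x_i},\qquad Z=\{x\in V(H):\langle w_x,g\rangle\ge W/4\}. \tag{6}$$

For each code of length $s$ with $1\le s\le512|V|$, call the failure of (4), for this $Z$ and $s$, a *bad event of size $s$*. Call the failure of (5) at a vertex a bad event of size $1$. A bad event of size $s$ has probability at most $N^{-13s}$.

Every vertex of the set $Z$ in (6) is within distance $2$ of some $x_i$. So the event of a code depends only on blocks that have a lift within distance $3$ of some $x_i$. A ball of radius $j$ in $H$ has at most $N^{j+1}$ vertices. Thus each event of size $s$ uses at most $sN^4$ blocks.

Conversely, a given block is used by at most
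$$s\cdot4N^4\cdot(N^6)^{s-1}\cdot3^s$$
codes of length $s$, and by at most $2N$ of the events for (5). So it is used by at most $N^{7s}$ events of size $s$.

Give each event $A$ of size $s$ the value $\xi_A=N^{-12s}$. Then
$$\sum_{A'\sim A}\xi_{A'}\le sN^4\sum_{j\ge1}N^{-5j}\le\frac{2s}N,\qquad\text{so}\qquad\prod_{A'\sim A}(1-\xi_{A'})\ge e^{-4s/N}\ge N^{-s}.$$
The local lemma applies. Fix $\sigma$ for which no bad event occurs.

**Step 3: an inequality for all sets.** For $x\in R$ put
$$b(x)=\epsilon(x)\big(w(x,R)-W/2\big).$$
If $x=(v,\epsilon)$, then $w(x,R)=\frac W2-\frac\epsilon2\sum_uw_{uv}\sigma_u$. So (5) gives $|b(x)|\le\gamma W$.

For $X\subseteq R$, let $b(X)=\sum_{x\in X}b(x)$, and let $r(X)$ be the total weight of the edges between $X$ and $R\setminus X$. For every $Z\subseteq V(H)$ we have
$$r(Z\cap R)=\tfrac14m(Z)+U_1(Z),\qquad b(Z\cap R)=U_2(Z)-\tfrac14U_3(Z). \tag{7}$$
The first identity is immediate. For the second, note that $\epsilon$ takes opposite values at the two ends of each edge. Edges inside $Z$ therefore cancel, giving
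$$\sum_{x\in Z\cap R}\epsilon(x)w(x,R)=\sum_{e\in\partial Z}\epsilon_Z(e)w_eI_e,\qquad W\sum_{x\in Z}\epsilon(x)=\sum_{e\in\partial Z}\epsilon_Z(e)w_e .$$
Also, the indicator of $(v,\epsilon)\in R$ is $(1+\epsilon\sigma_v)/2$, so
$$\sum_{x\in Z\cap R}\epsilon(x)=\frac12\sum_{x\in Z}\epsilon(x)+\frac12\sum_{(v,\epsilon)\in Z}\sigma_v .$$
These three equations give the second identity in (7).

Put $\lambda=6+512C_1(Q/W)\log N$. We claim that
$$|b(X)|\le\tfrac15r(X)+2\lambda|X|\qquad\text{for all }X\subseteq R. \tag{8}$$

*Choosing a counterexample.* Suppose (8) fails. For some $\theta\in\{\pm1\}$, the function
$$F(X)=\theta b(X)-\tfrac15r(X)-2\lambda|X|$$
has a positive maximum. Let $X$ attain it. For $x\in X$, the inequality $F(X)\ge F(X\setminus\{x\})$ gives
$$w(x,R)-2w(x,X)=r(X)-r(X\setminus\{x\})\le5\gamma W .$$
Since $w(x,R)\ge W/2-\gamma W$, it follows that
$$w(x,X)\ge W/5\qquad(x\in X). \tag{9}$$
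The function $F$ is additive over the components of $H[X]$. Replace $X$ by a component on which $F$ is positive. Then $H[X]$ is connected, $X$ violates (8), and (9) still holds.

*Approximating $X$ by a code.* Start with $g=0$. While some $x\in V(H)$ satisfies $|\langle w_x,\mathbf 1_X-g\rangle|>W/16$, add $a\frac W{16Q}w_x$ to $g$, where $a$ is the sign of this inner product. Each step decreases $\|\mathbf 1_X-g\|_2^2$ by at least
$$2\cdot\frac W{16Q}\cdot\frac W{16}-\Big(\frac W{16Q}\Big)^2Q=\frac{W^2}{256Q}.$$
So the process stops after $n\le256Q|X|/W^2$ steps, and $n\ge1$ by (9). At the end,
$$|w(x,X)-\langle w_x,g\rangle|\le W/16\qquad\text{for all }x\in V(H). \tag{10}$$

Let $x_1,\dots,x_n$ be the chosen vertices, with repetitions. Form a graph on $\{1,\dots,n\}$ by joining $i$ and $j$ when $\operatorname{dist}_H(x_i,x_j)\le5$. We check that this graph is connected.

By (9) and (10), each $x\in X$ has $\langle w_x,g\rangle>0$, so $x$ is within distance $2$ of some $x_i$. As $H[X]$ is connected, all indices $i$ with $\operatorname{dist}_H(x_i,X)\le2$ lie in one component. For any other index $i$ we have $w(x_i,X)=0$. So $\langle w_{x_i},g\rangle\ne0$ at the moment $x_i$ was chosen, and $x_i$ is within distance $2$ of an earlier $x_j$. Connectedness follows by induction on $i$.

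Traverse a spanning tree of this graph by a walk with at most $2n$ terms. Give each index its sign $a$ at the first visit, and $0$ at later visits. This yields a code whose vector is $g$ and whose length satisfies
$$s\le512\,Q|X|/W^2\le512|V| .$$

*Comparing $X$ with the coded set.* Let $Z$ be the set (6) of this code, and put $X'=Z\cap R$. By (10),
$$w(x,X)\ge\tfrac3{16}W\quad(x\in Z),\qquad w(x,X)\le\tfrac5{16}W\quad(x\notin Z).$$
Since $\sum_xw(x,X)=W|X|$, we get $|Z|\le6|X|$. Hence (4) gives
$$|U_i(Z)|\le\gamma\,m(Z)+\lambda|X|\qquad(i=1,2,3). \tag{11}$$

Each vertex of $X'\setminus X$ sends weight at least $W/8$ to $X$. Each vertex of $X\setminus X'$ sends weight at least $(\frac12-\gamma-\frac5{16})W\ge W/8$ to $R\setminus X$. Therefore $|X\triangle X'|\le16r(X)/W$, and so
$$r(X')\le17r(X),\qquad|b(X)-b(X')|\le16\gamma\, r(X).$$

By (7) and (11), $(\frac14-\gamma)m(Z)\le17r(X)+\lambda|X|$. Thus $m(Z)\le85r(X)+5\lambda|X|$. Using (7) and (11) again,
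$$|b(X)|\le16\gamma\,r(X)+\tfrac54\big(\gamma\,m(Z)+\lambda|X|\big)\le123\gamma\,r(X)+2\lambda|X| .$$
Since $123\gamma<1/5$, this contradicts the choice of $X$. So (8) holds.

**Step 4: correcting the degrees.** Give each edge $e$ of $H[R]$ capacity $w_e/5$. Add a new vertex, joined to every vertex of $R$ with capacity $2\lambda$. Prescribe net outflow $b(x)$ at each $x\in R$, and $-b(R)$ at the new vertex. By (8), such a flow exists.

Let $z_e$ be the flow along $e\in E(H[R])$ from its $+1$ end to its $-1$ end. Then $|z_e|\le w_e/5$. The net outflow from $x$ along edges of $H[R]$ is $\epsilon(x)d_z(x)$, so
$$\big|d_z(x)-\big(w(x,R)-W/2\big)\big|\le2\lambda .$$

Identify $H[R]$ with the corresponding subgraph of $G$. Put $y_e=(w_e-z_e)/2$ on its edges, and $y_e=0$ elsewhere. Then $y$ has bipartite support, and $|d_y(v)-W/4|\le\lambda$ for every $v$.

When $\sigma_u\ne\sigma_v$ we have $0.4w_{uv}\le y_{uv}\le0.6w_{uv}$. So every edge $uv$ satisfies
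$$(w_{uv}-y_{uv})^2\le(0.68+0.32\,\sigma_u\sigma_v)\,w_{uv}^2 .$$
By (5), $d_{(w-y)^2}(v)\le0.68Q+0.32\gamma Q\le0.69Q$. Take $C_0=512C_1$. ∎

## 5. The decomposition

We first record a rounding lemma, proved by the method of Beck and Fiala [3].

**Lemma 9.** *Let $G=(V,E)$ be a graph, and let $y_0,\dots,y_t:E\to[0,1]$ sum to $1$ on every edge. There is a partition $E=E_0\cup\dots\cup E_t$ such that $E_i\subseteq\operatorname{supp}y_i$ and $d_{E_i}(v)\le d_{y_i}(v)+4$ for all $v$ and $i$.*

*Proof.* We modify the numbers $y_i(e)$, never changing one that equals $0$ or $1$. Suppose that $n>0$ of them are fractional. We require two kinds of sums to stay fixed:

- The sum $\sum_iy_i(e)$, for each edge $e$ with a fractional entry. Such an edge has at least two fractional entries, so there are at most $n/2$ of these conditions.
- Each sum $d_{y_i}(v)$ with at least five fractional terms. Each entry lies in two degree sums, so there are at most $2n/5$ of these conditions.

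There are fewer than $n$ linear conditions in all. We can therefore move along a line that preserves them until another entry reaches $0$ or $1$. Repeat until all entries are integers. A degree sum changes only once it has at most four fractional terms, so it increases by at most $4$ in total. ∎

**Lemma 10.** *There are absolute constants $\Delta_0\ge3$ and $C_2$ with the following property. Every simple graph $G$ of maximum degree $\Delta\ge\Delta_0$ is the edge-disjoint union of bipartite graphs $B_0,\dots,B_{t-1}$ and a graph $G'$ such that*
$$t\le C_2\log\Delta,\qquad\Delta(G')\le\Delta^{2/3},\qquad\Delta(G')+\sum_i\Delta(B_i)\le\Delta+C_2\log\Delta .$$

*Proof.* Let $t$ be the least integer with $(3/4)^t\le\Delta^{-1/2}$. Define
$$Q_i=0.7^i\Delta,\qquad\lambda_i=C_0\Big(1+6\big(\tfrac{14}{15}\big)^i\log\Delta\Big),\qquad W_0=\Delta,\qquad W_{i+1}=\tfrac34W_i+\lambda_i .$$
Then $t=O(\log\Delta)$ and $\Lambda:=\sum_{i<t}\lambda_i=O(\log\Delta)$. Since $0.7>(3/4)^{3/2}$, for large $\Delta$ and all $i<t$ we have
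$$\Delta^{1/4}\le Q_i\le(3/4)^i\Delta\le W_i\le\Delta .$$

We construct weightings $w_i:E\to[0,1]$ such that
$$d_{w_i}(v)\le W_i,\qquad d_{w_i^2}(v)\le Q_i\qquad(v\in V).$$
Start with $w_0\equiv1$.

Given $w_i$ with $i<t$, take $\Delta^2+1$ disjoint copies of the weighted graph. For each $v$, join its copies by a clique whose edges have weight $(W_i-d_{w_i}(v))/\Delta^2\le1/\Delta$. The resulting graph is simple and has maximum degree at most $N=\Delta^3$. All its weighted degrees equal $W_i$. The sum of the squared weights at each vertex is at most $Q=\min(Q_i+1,W_i)$.

For large $\Delta$ we have $Q\ge(\log N)^2$ and $Q/W_i\le2(14/15)^i$. So Proposition 8 applies, with degree error at most $\lambda_i$. Let $y_i$ be the restriction of the resulting function to one copy of $G$, and put $w_{i+1}=w_i-y_i$. Restriction only removes nonnegative terms from the degree sums. Hence $y_i$ has bipartite support, and
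$$d_{y_i}(v)\le\tfrac14W_i+\lambda_i,\qquad d_{w_{i+1}}(v)\le\tfrac34W_i+\lambda_i=W_{i+1},\qquad d_{w_{i+1}^2}(v)\le0.69(Q_i+1)\le Q_{i+1}.$$
This completes the construction.

Apply Lemma 9 to $y_0,\dots,y_{t-1},w_t$. We obtain bipartite graphs $B_i$ and a graph $G'$ with
$$\Delta(B_i)\le\tfrac14W_i+\lambda_i+4=W_i-W_{i+1}+2\lambda_i+4$$
and
$$\Delta(G')\le W_t+4\le\sqrt\Delta+\Lambda+4\le\Delta^{2/3}.$$
The terms $W_i$ telescope, so the maximum degrees sum to at most $\Delta+2\Lambda+4(t+1)=\Delta+O(\log\Delta)$. ∎

*Proof of Theorem 3.* Define the *excess* of a decomposition as the sum of the maximum degrees of its pieces minus the maximum degree of the graph. We show by induction on $\Delta$ that the number of pieces and the excess can both be made at most $C'\log\Delta$.

For $2\le\Delta<\Delta_0$, use a decomposition into at most $\Delta+1$ matchings. Choose $C'\ge\max(3C_2,2)$ large enough to cover these cases.

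For $\Delta\ge\Delta_0$, apply Lemma 10. If $\Delta(G')\le1$, take $G'$ as a single piece. Otherwise decompose $G'$ by induction. In either case, the total number of pieces and the total excess are each at most
$$C_2\log\Delta+\tfrac23C'\log\Delta\le C'\log\Delta. \qquad ∎$$

*Proof of Theorem 1.* Apply Theorem 2 to the decomposition given by Theorem 3. This yields $\mathrm{AT}'(G)\le\Delta+5C'\log\Delta$. ∎

## 6. Consequences and limits

Let $\chi''$ and $\chi''_\ell$ denote the total chromatic number and its list version. Noel [21] recently showed that they can differ. Since $\chi''\ge\Delta+1$, the next result shows that the difference is at most logarithmic in $\Delta$.

**Corollary 11.** *Every simple graph of maximum degree $\Delta\ge2$ satisfies $\chi''_\ell(G)\le\Delta+O(\log\Delta)$.*

*Proof.* Given lists of size $\chi'_\ell(G)+2$, colour the vertices greedily. Delete the colours of its two ends from the list of each edge, and colour the edges from the remaining lists. Now apply Theorem 1. ∎

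For multigraphs of maximum multiplicity $\mu$, Vizing's theorem gives $\chi'\le\Delta+\mu$. We obtain a list version with a logarithmic factor in the second term.

**Corollary 12.** *Every multigraph of maximum degree $\Delta$ and maximum multiplicity $\mu\ge1$ satisfies*
$$\chi'_\ell(G)\le\mathrm{AT}'(G)\le\Delta+O\big(\mu\log(2+\Delta/\mu)\big).$$

*Proof.* Order the vertices, and direct every edge from its smaller end to its larger end. Call an edge set *special* if it is a parallel class, the set of edges leaving a vertex, or the set of edges entering a vertex.

Form a network with a source joined to an out-copy of each vertex, an arc from an out-copy to an in-copy for each parallel class, and each in-copy joined to a sink. Giving every edge the value $1/\mu$ defines a flow. By integrality of flows, some edge set contains $\lfloor|S|/\mu\rfloor$ or $\lceil|S|/\mu\rceil$ edges of every special set $S$. Remove this set and repeat with $\mu-1$ in place of $\mu$.

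This gives $\mu$ classes, each containing at most $\lceil|S|/\mu\rceil$ edges of every original special set $S$. Each class is therefore a simple graph of maximum degree at most $\Delta/\mu+2$. Apply Theorem 3 to each class that is not already a matching, and then apply Theorem 2 to all the pieces together. ∎

Vizing's conjecture, and even a bound of the form $\Delta+O(1)$, are not settled here. Theorem 2 alone cannot give such a bound, because $K_{\Delta+1}$ needs logarithmically many bipartite pieces. Lemma 4, however, does not require the pieces to be bipartite. To obtain $\Delta+O(1)$, it would suffice to embed every simple graph in a regular multigraph of degree $\Delta+O(1)$ that splits into boundedly many regular factors with nonzero central coefficient.
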